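\documentclass[a4paper]{article}

\usepackage{amsfonts,amsmath,amssymb}

\newtheorem{thm}{Theorem}
\newtheorem{propn}[thm]{Proposition}
\newtheorem{lemma}{Lemma}
\newtheorem{cor}{Corollary}

\newcommand{\Z}{\mathbb Z}
\newcommand{\Area}{\mathrm{Area}}
\newcommand{\Diam}{\mathrm{Diam}}
\newcommand{\FL}{\mathrm{FL}}
\newcommand{\val}{\mathrm{val}}
\newcommand{\pos}{\mathrm{pos}}
\newcommand{\I}{\mathcal I}
\newcommand{\G}{\mathcal G}

\begin{document}

\title{The Optimal Bound on Filling Length\\ in Finitely Presented Groups}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
Gersten and Riley bounded the filling length function of a finitely presented group by $g\log f$, where $f$ and $g$ are simultaneously realisable isoperimetric and isodiametric functions. A theorem of Liokumovich, Nabutovsky and Rotman sharpens this to $g\log(2+f/g^2)$. Our main result is that the sharpened bound is optimal. It is attained by finitely presented groups for $f$ ranging from a fixed power of $g$ up to $\exp\exp g$, and the exponent $2$ cannot be increased. In particular, there is a finitely presented group with linear isodiametric function, exponential filling length function and doubly exponential Dehn function. This answers questions of Gromov, of Stallings, and of Gersten and Riley.
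\end{abstract}

\section{Area, diameter and filling length}

Let $\Gamma=\langle\mathcal A\mid\mathcal R\rangle$ be a finitely presented group. A word $w$ is \emph{null-homotopic} if it represents $1$ in $\Gamma$. The \emph{area} of a van Kampen diagram for $w$ is its number of 2-cells. Its \emph{diameter} is the greatest distance, in its own 1-skeleton, from the base point to a vertex. We write $\Area(w)$ and $\Diam(w)$ for the least values over all diagrams for $w$.

A \emph{null-sequence} for $w$ is a sequence of words leading from $w$ to the empty word. Each step inserts or deletes an inverse pair of letters, or replaces a subword $u$ by $v$, where $uv^{-1}$ is a cyclic permutation of an element of $\mathcal R^{\pm1}$. The \emph{filling length} $\FL(w)$ is the least $\ell$ such that some null-sequence for $w$ consists of words of length at most $\ell$ (see \cite{Birget,Riley}).

Maximising $\Area$, $\Diam$ and $\FL$ over null-homotopic words of length at most $n$ gives the \emph{Dehn function} $f_0$, the \emph{optimal isodiametric function} $g_0$ and the \emph{filling length function} $h_0$. We write $f\preceq g$ if $f(n)\le Cg(Cn+C)+Cn+C$ for some $C$, and $f\simeq g$ if also $g\preceq f$. Up to $\simeq$ the three functions depend only on $\Gamma$. Following \cite{GR}, we call $(f,g)$ an \emph{AD-pair} if each null-homotopic word of length at most $n$ has a single diagram with area at most $f(n)$ and diameter at most $g(n)$.

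We shall find AD-pairs algebraically. Say that $w$ has \emph{cost} $(A,D)$ if it is freely equal to a product of at most $A$ words $zr^{\pm1}z^{-1}$ with $r\in\mathcal R$ and $|z|\le D$. The folding in the proof of van Kampen's lemma then yields a diagram of area at most $A$ and diameter at most $D+|w|+\max|r|$ (see \cite{Gersten93,Riley}). The cost of replacing $u$ by $v$ is the cost of $uv^{-1}$. Conjugating by $z$, or making the replacement after a prefix $z$, adds $|z|$ to $D$. Moreover:
\begin{equation}\label{product}
\text{a product of words of costs $(A_i,D)$ has cost $(\textstyle\sum_i A_i,\,D)$.}
\end{equation}
It is essential for us that $D$ does not grow with the number of factors.

\section{Relationships between the filling functions}\label{known}

The following results are the background to this paper.

\medskip
\noindent\textbf{Examples}
\begin{enumerate}
\item One always has $g_0\preceq h_0$, and Gersten and Gromov showed that $f_0\preceq\exp h_0$ (see \cite[5.C]{Gromov}).
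\item Cohen \cite{Cohen} and Gersten \cite{Gersten91} proved that $f_0\preceq\exp\exp(g_0+n)$. The bound is realised together with $g_0$, so AD-pairs with $f$ beyond a double exponential of $g$ are of no interest.
\item Gersten and Riley \cite{GR} proved that $h_0\preceq g\log(f+1)$ for every AD-pair $(f,g)$. With the previous item this gives $h_0\preceq\exp(g_0+n)$.
\item Frankel and Katz \cite{FK} built Riemannian discs of bounded diameter and perimeter but unbounded filling length. Liokumovich, Nabutovsky and Rotman \cite[Main Theorem A and Theorem 1.2]{LNR} proved the matching upper bound. For a Riemannian disc of area $A$, diameter $D$ and perimeter $n$, the boundary contracts through loops based at any given boundary point and of length at most
\begin{equation}\label{LNR}
n+200\,D\max\{1,\ \ln(\sqrt A/D)\}.
\end{equation}
\end{enumerate}

The discs of Frankel and Katz do not come from a group. Gromov \cite[5.C]{Gromov} asked whether $h_0\preceq g_0$ for all finitely presented groups. Stallings asked whether $f_0\preceq\exp g_0$. Gersten and Riley \cite{GR} asked whether $(\exp g_0,g_0)$ is always an AD-pair, which would force $h_0\preceq g_0^2$. To our knowledge all three questions have remained open; see \cite[Section 3.1]{Riley} and the introduction to \cite{LNR}. We shall see that each has a negative answer.

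\section{Flows in layered graphs}\label{graphs}

We first need a combinatorial lemma. Fix integers $r\ge2$ and $m\ge1$, and put $W=2^{4r}$. For each \emph{level} $j=0,\dots,m+1$ and each $(a,b)\in\{0,\dots,W-1\}\times\Z/W^2$, take a complete binary tree $\mathcal T_{j,a,b}$ of depth $4r$. Direct its edges away from the root and number its leaves $0,\dots,W-1$. For $j\le m$, add an edge from leaf $v$ of $\mathcal T_{j,a,b}$ to the root of $\mathcal T_{j+1,v,av+b}$, and call this root a \emph{target} of $\mathcal T_{j,a,b}$. The resulting directed graph is $\G(r,m)$. Its \emph{apex} $o$ is the root of $\mathcal T_{0,0,0}$.

Every vertex has at most two children, and distinct leaves of a tree have distinct targets. Two distinct trees share at most one target. Indeed, if $av+b\equiv a'v+b'$ for two values $v=v_1,v_2$, then $W^2$ divides $(a-a')(v_1-v_2)$, so $a=a'$ and then $b=b'$.

A \emph{defect} of an integer-valued function $c$ on the vertices is a vertex $\nu$ at which $c(\nu)$ differs from the sum of $c$ over the parents of $\nu$. Let $\pi_\nu(\nu')$ be the number of directed paths from $\nu$ to $\nu'$. The only defect of $\pi_\nu$ is $\nu$.

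\begin{lemma}\label{flow}
Suppose $4^r>8mr$. Let $c_0=\pi_o,\ c_1,\dots,c_T=0$ be functions such that consecutive ones differ at no more than one vertex. Then some $c_t$ has at least $m(r-1)$ defects.
\end{lemma}

\noindent\emph{Proof.} We may assume that every $c_t$ has at most $mr$ defects. Call a time interval $[s,t]$ \emph{$j$-active} if $c_s$ and $c_t$ differ at more than $2mr$ roots of level $j$. The interval $[0,T]$ is $1$-active, since $\pi_o$ is non-zero at $W$ roots of level $1$. We show that, for $1\le j\le m$, every $j$-active interval contains a $(j+1)$-active interval throughout which there are at least $r-1$ defects in level $j$. Applying this $m$ times proves the lemma.

Shrink the given interval to a minimal $j$-active interval $[s,t]$. There is a tree $\mathcal T$ of level $j$ at whose root $c_s$ and $c_t$ differ, and in which neither has a defect. So $c_s$ and $c_t$ take different constant values on $\mathcal T$. Let $\chi_i$ be the indicator function of the set of vertices of $\mathcal T$ where $c_i=c_t$, and let $\sigma_i$ be its sum over the leaves. Then $\sigma_i$ passes from $0$ to $W$ in steps of size at most one.

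Put $\sigma=4^r(1+4+\dots+4^{r-1})$. Choose $[s',t']\subset[s,t]$ on which $\sigma_i$ passes from $\sigma$ to $\sigma+4^r-1$ without leaving that range. For $i\in[s',t']$ the binary expansion of $\sigma_i$ has at least $r$ maximal runs of ones. On the other hand,
\[
\sigma_i=\chi_i(\text{root})\,W+\sum_{\nu\ne\text{root}}\bigl(\chi_i(\nu)-\chi_i(\text{parent of }\nu)\bigr)\,2^{\text{height}(\nu)},
\]
and only defects contribute to the sum. Evaluate this by doing the additions first. Adding or subtracting a power of two complements one block of consecutive digits, so it changes the number of runs by at most one. Hence $c_i$ has at least $r-1$ defects in $\mathcal T$.

It remains to see that $[s',t']$ is $(j+1)$-active. The functions $c_{s'}$ and $c_{t'}$ differ at $4^r-1$ or more leaves of $\mathcal T$. By minimality of $[s,t]$ they differ at no more than $2mr$ roots of level $j$, and at most $2mr$ trees contain a defect of either. So they agree on all but $4mr$ trees of level $j$. Each of these exceptional trees, other than $\mathcal T$, shares at most one target with $\mathcal T$. Discard the shared targets, and also the at most $2mr$ targets that are defects at time $s'$ or $t'$. At least $4^r-1-6mr$ targets remain at which exactly one parent has changed value, and so $c_{s'}\ne c_{t'}$ there. Since $4^r$ and $8mr$ are multiples of $8$, this number exceeds $2mr$. \hfill$\Box$

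\begin{cor}\label{graph}
For an integer $d\ge1$ put $r=\lceil\log_2d\rceil+3$ and $m=\lceil d/r\rceil$. Then $\G(r,m)$ has $O(d^{C})$ vertices for an absolute constant $C$. At most $2^{50d}$ directed paths start at any vertex, and at least $2^d$ start at $o$. Every sequence as in Lemma \ref{flow} contains a function with at least $d/2$ defects.
\end{cor}

\noindent\emph{Proof.} We have $r\le d+2$ and $d\le mr\le d+r$. So $8mr\le32d<4^r$ and $m(r-1)\ge d/2$. At most $2^{(4r+1)(m+2)}\le2^{50d}$ paths start at any vertex, and at least $W^m$ start at $o$. \hfill$\Box$

\medskip
\noindent\emph{Remark.} Binary trees are also the obstruction in \cite{FK}. The overlap pattern of our trees is a design of the kind used by Nisan and Wigderson \cite{NW}. Energy barriers are related to a variant of filling length in \cite{BHM}.

\section{The optimal bound on the filling length function}\label{main}

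We begin with the upper bound. It is a translation of (\ref{LNR}), and the credit for it belongs to \cite{LNR}.

\begin{thm}\label{upper}
If $(f,g)$ is an AD-pair for a finite presentation and $g\ge1$, then
\[h_0(n)\preceq g(n)\log\bigl(2+f(n)/g(n)^2\bigr).\]
\end{thm}

\noindent\emph{Proof.} Take a diagram $\mathcal D$ for a word $w$ of length $n$, with area at most $f=f(n)$ and diameter at most $g=g(n)$. Cone each 2-cell into unit equilateral triangles, and attach a collar of $n$ unit squares along the boundary circuit. This gives a topological disc even if $\mathcal D$ is singular. Rounding off the cone points produces a Riemannian disc of perimeter $n$, area $O(f+n)$ and diameter $O(g)$.

The expression (\ref{LNR}) increases with $A$ and $D$, and $g\ln(1+n/g^2)\le n$. So the boundary contracts through based loops of length at most some $\ell=O(g\log(2+f/g^2)+n)$. Choose finitely many of these loops, each uniformly within distance $1$ of the next, and divide each into at most $\ell+1$ arcs of length at most $1$.

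Send each division point to the element of $\Gamma$ at a nearest vertex of $\mathcal D$. Only finitely many shapes of cell occur, so points at bounded distance go to elements at bounded distance. Joining successive images by geodesics gives words of length $O(\ell)$, of which the first can be taken to be $w$ and the last to be empty. Consecutive words bound a ladder whose faces have bounded perimeter. Crossing the faces in order gives a null-sequence of words of length $O(\ell)$. \hfill$\Box$

\medskip
There are only countably many finitely presented groups, so a converse needs a regularity assumption.

\medskip
\noindent\textbf{Definition} A pair $(f,g)$ of non-decreasing integer functions is \emph{constructible} if, for large $n$:
\begin{itemize}
\item $n\le g(n)\le f(n)\le 2^{2^{g(n)}}$, and
\item a Turing machine computes $g(n)$ and $\lfloor\log_2f(n)\rfloor$ from $n$, all in binary, in space linear and time polynomial in $\log(g(n)\log f(n))$.
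\end{itemize}

Our main theorem is the following.

\begin{thm}\label{optimal}
Let $(f,g)$ be constructible, and suppose that one of the following holds.
\begin{enumerate}
\item[\rm(I)] For some integer $k\ge1$ and all large $n$ we have $g(n)\ge n^k$, $f\ge g^{2+11/k}$ and $\log f\le g^{O(1)}$.
\item[\rm(II)] $\log f(n)/g(n)\to\infty$.
\end{enumerate}
Then there is a finitely presented group that has an AD-pair of the form $(Cf(Cn),Cg(Cn))$ and satisfies
\[g_0\simeq g\qquad\text{and}\qquad h_0\simeq g\log f\simeq g\log(2+f/g^2).\]
Moreover $f_0\succeq f^\varepsilon$ for some $\varepsilon>0$.
\end{thm}

In particular the theorem covers every constructible pair with $f\ge g^{13}$ for which $\log f$ is eventually below or eventually above $g^2$.

We prove a more precise statement. From now on put
\[
\begin{array}{lll}
R(n)=n,& N=\lceil g(n)^{1/k}\rceil &\text{in case (I)},\\[2pt]
R(n)=2^n,& N=2^{g(n)} &\text{in case (II)}.
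\end{array}
\]
Thus $R(n)\le N$. We often suppress the argument $n$, which is assumed large. Implied constants never depend on $n$ or on the words considered.

\begin{propn}\label{precise}
Let $(f,g)$ be as in Theorem \ref{optimal}, let $0<\varepsilon\le1$ be rational, and put $d=\lceil\varepsilon\lfloor\log_2f\rfloor\rceil$. There are a finite presentation and a constant $C$ with the following properties.
\begin{enumerate}
\item[\rm(a)] Every null-homotopic word of length at most $n/C$ has cost $(A,Cg)$, where $A=C\,2^{50d}g^2N^{10}$ in case {\rm(I)} and $A=2^{50d}N^C$ in case {\rm(II)}.
\item[\rm(b)] There are null-homotopic words $w_n$ with $|w_n|\le Cn$ and
\[\Area(w_n)\ge2^d,\qquad\Diam(w_n)\ge g/C,\qquad\FL(w_n)\ge gd/C.\]
\end{enumerate}
\end{propn}

This implies Theorem \ref{optimal}. In case (I) we have $g^2N^{10}=O(f^{1-1/(2k+11)})$, and we take $\varepsilon=1/(50(2k+11))$. In case (II) we take $\varepsilon=1/100$ and note that $N^C\le\sqrt f$ for large $n$. Either way $A=O(f)$. So (a) gives the AD-pair, Theorem \ref{upper} gives the upper bound on $h_0$, and (b) gives the lower bounds. In both cases $f\ge g^{2+\delta}$ for some $\delta>0$, so $\log(2+f/g^2)$ is comparable to $\log f$.

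The idea of the construction is contained in (\ref{product}). Suppose each of a family of short loops can be replaced, using short conjugators, by a product of two others. Then this recursion can run for very many generations without increasing the diameter. Section \ref{groups} builds such recursions into groups, and Section \ref{machine} chooses one that follows the graphs of Section \ref{graphs}.

\section{Branching machines and groups}\label{groups}

Let $F$ be the free group on $a_0,a_1,e$, and put $J=F\times F$.

\medskip
\noindent\textbf{Definition} A \emph{branching machine} has finitely many integer registers $\mathsf r_i$ and finitely many states. Each state carries one of the following instructions.
\begin{itemize}
\item An \emph{assignment} $\mathsf r_i\leftarrow\mathsf r_{i'}+c$ or $\mathsf r_i\leftarrow c$, with $c$ a constant, together with a next state.
\item A \emph{test} of whether an integer affine function of the registers is non-negative, with a next state for each outcome.
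\item A \emph{fork}, which lists zero, one or two next states, each with a \emph{move} in $J$ of length at most one. A fork may also \emph{drop a marker}.
\end{itemize}

By inserting idle assignments we may assume that the next states of an instruction differ from each other and from the current state.

A \emph{configuration} is a state together with values for the registers. Running the machine from any configuration produces a rooted tree. The \emph{position} of a node is the product of the moves leading to it. If the tree is finite, the \emph{value} of the configuration is the sum, in the group ring $\Z J$, of the positions of the nodes that drop markers.

\begin{propn}\label{simulation}
Suppose that, for all large $n$, every tree of a branching machine whose initial registers are bounded by $R(n/2)$ has at most $S'$ nodes, at most $S$ forks, registers of size $O(N)$ and positions of length $O(g)$. Then there are a finitely presented group $\Gamma$, a constant $C$, and a function $\I$ from null-homotopic words to $\Z J$ with the following properties.
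\begin{enumerate}
\item[\rm(1)] Every null-homotopic word of length at most $n/C$ has cost
\[\bigl(Cn^3(gS+ES'),\ Cg\bigr),\]
where $E=N^3$ in case {\rm(I)} and $E=N^C$ in case {\rm(II)}.
\item[\rm(2)] $\I$ vanishes on the empty word, and each step of a null-sequence changes it by $0$ or by $\pm j$ for some $j\in J$. Also $\Area(w)\ge\|\I(w)\|_1$, and $\Diam(w)\ge|j|/C$ for every $j$ in the support of $\I(w)$.
\item[\rm(3)] For each $w$ there is a path in the Cayley graph of $J$, starting at $1$ and of length at most $C|w|$, such that $\I(w)$ is an integer combination of terms $j$ and $j\cdot(\text{value of a configuration})$ with $j$ on the path.
\item[\rm(4)] The value of any configuration with registers bounded by $R(n)$ equals $\I(w)$ for some $w$ with $|w|\le Cn$.
\end{enumerate}
\end{propn}

Several ingredients of the proof are classical. Computing with residue classes goes back to the modular machines of Aanderaa and Cohen \cite{AC}. The HNN extension below is Higman's ``rope trick'' \cite{Higman}. Bounding area from below by a cocycle is standard (see \cite{BMS}). The construction differs from that of Sapir, Birget and Rips \cite{SBR} in that the running time of the machine does not contribute to the diameter.

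\medskip
\noindent\emph{Proof of Proposition \ref{simulation}.} There are four steps.

\medskip
\noindent\emph{Step 1. Storing configurations in a group.} Let $V$ be a direct sum of copies of $\Z^2$, one for each register and one more called the \emph{scratch}. Put $U=V\rtimes\langle t\rangle$. Here $t$ acts trivially in case (I), and acts on each summand by $\Theta=\left(\begin{smallmatrix}2&1\\1&1\end{smallmatrix}\right)$ in case (II).

A word of length $\ell$ represents some $t^iv$ with $|i|\le\ell$ and $\|v\|\le R(O(\ell))$. Conversely, $t^iv$ has length $O(|i|+\|v\|)$ in case (I), and length $O(|i|+\log(2+\|v\|))$ in case (II). For the latter bound, the matrices $\Theta^i+\Theta^{-i}$ are the scalars $3,7,18,\dots$; expand each coordinate of $v$ greedily in these and use Horner's scheme.

Say that a word or a replacement is \emph{cheap at scale $\ell$} if it has cost $(O(\ell^2),O(\ell))$ in case (I), or cost $(2^{O(\ell)},O(\ell))$ in case (II). Null-homotopic words in $U$ are cheap at the scale of their length. This is clear in case (I). In case (II), $U$ is asynchronously combable \cite{Bridson}: follow $t^i$ by a path close to the segment from $0$ to $v$. So $U$ has linear filling length \cite{Gersten95,Riley}, and a null-sequence without repetitions has the required cost. The same property then holds for groups built from $U$ and $\Z$ by direct and free products. In case (I) these are right-angled Artin groups. In case (II), sort the letters of commuting factors and delete null-homotopic subwords in free factors.

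Let $Q$ consist of the states of the machine together with two extra states $q',q''$ for each test $q$. A pair $(q,t^iv)\in Q\times U$ will be called an \emph{extended configuration}. The registers are the first coordinates of the corresponding summands of $v$. A square integer matrix $M$ indexed by the summands acts on $V$ and commutes with $t$, so it extends to an endomorphism of $U$ fixing $t$. A \emph{rule} is a family of transitions
\[
(q_0,M_0(u)h_0)\ \longrightarrow\ (q_1,M_1(u)h_1),\dots,(q_p,M_p(u)h_p)\qquad(u\in U).
\]
Here $0\le p\le2$, the states $q_i$ are distinct, and $h_i\in V$. A rule also specifies moves $j_1,\dots,j_p\in J$ and a number $\mu\in\{0,1\}$ of markers.

An assignment or a fork is given by one rule with $M_0=I$ and $h_0=0$. A test $q$ is given by the following rules, which have no moves or markers.
\begin{itemize}
\item Pass from $q$ to $q'$, overwriting the scratch so that its first coordinate is the affine function being tested.
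\item For each $\delta\in\{0,1\}^2$, pass from $q'$ with scratch $2\mathbf s+\delta$ to $q''$ with scratch $\mathbf s$.
\item Pass from $q''$ to $q'$, changing nothing else.
\item For each $\mathbf s\in\{0,-1\}^2$, an \emph{exit rule}, in which $M_0$ kills the scratch. It passes from $q'$ with scratch $\mathbf s$ to the state for the outcome ``non-negative'' if the first coordinate of $\mathbf s$ is $0$, and to the other state otherwise.
\end{itemize}

Giving priority to exit rules, we obtain a finite tree from every extended configuration, and hence a value $\val(q,u)\in\Z J$. This is the value of a configuration of the machine. For every rule and every $u\in U$,
\begin{equation}\label{val}
\val(q_0,M_0(u)h_0)=\mu+\sum_{i=1}^p j_i\,\val(q_i,M_i(u)h_i).
\end{equation}
This holds by definition, except when a halving rule is applied with scratch in $\{0,-1\}^2$. In that case the next rule returns to the same extended configuration, so (\ref{val}) still holds.

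Suppose we start at $(q,t^iv)$ with $|i|\le n$ and $\|v\|\le R(n/2)$. The exponent $i$ never changes, and the second coordinates of the register summands are only copied or erased. So all vectors remain of size $O(N)$, and each instruction takes $O(\log N)$ rules. The elements of $U$ involved have length $O(N)$ in case (I), and length $O(g)$ in both cases.

\medskip
\noindent\emph{Step 2. The group.} Let $P=J\times\prod_{q\in Q}U_q$, where each $U_q$ is a copy of $U$. Introduce \emph{lamp letters} $x_q,y_q$ for $q\in Q\cup\{*\}$. For $q\in Q$, let the $P$-orbit of $x_q$ be a copy of $U_q$ and that of $y_q$ a copy of $U_q\times J$. Let the orbit of $x_*$ be a point and that of $y_*$ a copy of $J$. In each case $P$ acts by left multiplication through the projection. Let $\Lambda$ be the free abelian group on the union of these orbits, and put $G=\Lambda\rtimes P$.

Let $K=(P*\langle\alpha\rangle)\times(P*\langle\beta\rangle)$, and let $L\le K$ be generated by $\alpha$, $\beta$ and the diagonal copy of $P$. Then $L$ consists of the pairs $(k_1,k_2)$ whose entries have the same image $\bar k$ in $P$. Indeed, such a pair equals $k_1\bar k^{-1}k_2$ when all letters from $P$ are read diagonally. This formula also shows that $L$ is undistorted in $K$.

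We have $L=(F_\alpha\times F_\beta)\rtimes P$, where $F_\alpha$ and $F_\beta$ are free on the $P$-conjugates of $\alpha$ and $\beta$. So an endomorphism $\psi$ of $P$ and elements $\lambda_\alpha,\lambda_\beta\in\Lambda$ define a homomorphism $\phi:L\to G$, which is $\psi$ on $P$ and sends $\alpha,\beta$ to $\lambda_\alpha,\lambda_\beta$. We use the following finite list.
\begin{enumerate}
\item[(i)] For each pair $\xi,\eta$ of lamp letters, possibly equal, such that $\{\xi,\eta\}$ is not of the form $\{x_q,y_q\}$ with $q\in Q\cup\{*\}$: take $\psi=\mathrm{id}$, $\lambda_\alpha=\xi$ and $\lambda_\beta=\eta$.
\item[(ii)] For each rule: let $\psi$ project to the $U_{q_0}$-coordinate $u$ and then map it to $(M_i(u))_i\in\prod_{i=0}^pU_{q_i}$. Regarding $h_i$ as an element of $U_{q_i}$, take
\[
\lambda_\alpha=-h_0x_{q_0}+\sum_{i=1}^ph_ix_{q_i}+\mu x_*,\qquad
\lambda_\beta=y_{q_0}+\sum_{i=1}^pj_iy_{q_i}+\mu y_*.
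\]
\end{enumerate}
We spell $\lambda_\alpha$ and $\lambda_\beta$ as the evident products of conjugates of lamp letters.

Define $\Gamma$ to be the multiple HNN extension of $G\times K$ with a stable letter $s_\phi$ for each $\phi$ on the list, and with
\[s_\phi^{-1}\,l\,s_\phi=\phi(l)\,l\qquad(l\in L).\]
Killing $G$ and the stable letters retracts $\Gamma$ onto $K$. With the convention $[x,y]=xyx^{-1}y^{-1}$, let $\mathcal R$ be the finite set consisting of:
\begin{itemize}
\item the relators of $P\le G$ and of $K$;
\item the commutators of the generators of $G$ with those of $K$;
\item the commutators of each lamp letter with the generators of those direct factors of $P$ that fix it;
\item the HNN relators for the generators $l$ of $L$;
\item the \emph{marker relator} $[x_*,y_*]$.
\end{itemize}
All of these hold in $\Gamma$. The next step bounds the cost over $\mathcal R$ of every null-homotopic word, and so also shows that $\mathcal R$ presents $\Gamma$.

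\medskip
\noindent\emph{Step 3. The upper bound.} Let $z$ be a word in the generators of $L$ that represents $1$. The HNN relators and the commutators turn $s_\phi^{-1}zs_\phi$ into $\phi(z)z$, and $z$ is cheap in $K$. Hence $\phi(z)$ is cheap at scale $|z|$. We apply this to the words $z=[u\alpha u^{-1},\beta]$ with $u\in P$.

From (i) we find that $[u\xi u^{-1},\eta]$ is cheap at scale $|u|+1$ for every pair listed there. Now put
\[X_q(u)=[ux_qu^{-1},y_q]\qquad(q\in Q,\ u\text{ a word in the generators of }U_q).\]
Consider a rule and some $u\in U$. Let $u_i$ be a word for $M_i(u)h_i$, and put $x_i=u_ix_{q_i}u_i^{-1}$ and $y_i=j_iy_{q_i}j_i^{-1}$, with $j_0=1$. From (ii), the word
\[[\,x_0^{-1}x_1\cdots x_p\,x_*^\mu,\ y_0y_1\cdots y_p\,y_*^\mu\,]\]
is cheap at the scale of $u$ and the $u_i$.

The states $q_i$ are distinct, so terms with different subscripts commute cheaply. Using these commutations and the marker relator, we find that $[x_0^{-1},y_0]\prod_{i\ge1}[x_i,y_i]$ is cheap. Conjugating by $x_0$ turns the first factor into $[x_0,y_0]^{-1}$, and $x_0$ commutes cheaply with the other factors. Finally $j_i$ commutes cheaply with $x_i$. So the replacement
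\begin{equation}\label{recursion}
X_{q_0}(u_0)\ \longmapsto\ \prod_{i=1}^p j_i\,X_{q_i}(u_i)\,j_i^{-1}
\end{equation}
is cheap at the same scale.

Let $u=t^iv$ with $|i|\le n$ and $\|v\|\le R(n/2)$. To a node $(\tilde q,\tilde u)$ at position $j$ in the tree of $(q,u)$, attach the word $jX_{\tilde q}(\tilde u)j^{-1}$. Here $\tilde u$ is spelt by a shortest word, and $j$ by a reduced word in the first factor of $J$ followed by one in the second. These words all have length $O(g)$.

By (\ref{recursion}), the word at a node can be replaced by the product of the words at its children, using conjugators of length $O(g)$. The area needed is $O(E)$ per instruction of the machine, plus $O(g)$ at each fork to respell the positions. Working up from the leaves and using (\ref{product}), we conclude that
\begin{equation}\label{Xcost}
X_q(u)\ \text{ has cost }\ \bigl(O(gS+ES'),\,O(g)\bigr).
\end{equation}

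Next let $w$ be a word of length $\ell$ representing $1$ in $G$. Its lamp letters contribute signed basis elements of $\Lambda$ that sum to zero. Choose two that cancel, and slide the first along the word until it meets the second. While it moves it has the form $u\xi^{\pm1}u^{-1}$ with $u\in P$ and $|u|\le\ell$. On arrival $u$ fixes $\xi$, and the pair can be deleted cheaply. What remains is $w$ with two letters removed.

Repeating this leaves a null-homotopic word in $P$. All intermediate words have length $O(\ell)$, and we have used $O(\ell^2)$ commutators $[u\xi u^{-1},\eta]$, conjugated by words of length $O(\ell)$. Each is cheap, or else is cheaply converted into some $X_q(\tilde u)$ with $|\tilde u|\le\ell$ by removing the letters of $u$ that fix $x_q$.

Finally let $w$ be any null-homotopic word in $\Gamma$, of length $\ell$. We remove its stable letters in pairs. At each stage the current word is obtained from $w$ by replacing disjoint subwords $w'$ with words of length at most $C_0|w'|$ that have no stable letters and represent the same elements.

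If stable letters remain, Britton's lemma supplies a subword $s_\phi^{\pm1}zs_\phi^{\mp1}$ such that it and $z$ represent $l$ and $\phi(l)l$, in some order, for some $l\in L$. It arises from a subword $w'$ of $w$. The retraction onto $K$ sends $w'$ to $l$, so $l$ has length $O(|w'|)$ in $L$. Thus $l$ and $\phi(l)l$ have spellings of length at most $C_0|w'|$, with $C_0$ independent of the stage. We replace $z$ by the appropriate spelling, and remove the two stable letters using the HNN relators.

Each stage, and the disposal of the final word, requires one null-homotopic word in $G\times K$ of length $O(\ell)$. This splits cheaply into one in $G$ and one in $K$. In total we use $O(\ell^3)$ words $X_q(u)$ with $|u|=O(\ell)$ and $O(\ell^3)$ words that are cheap at scale $\ell$, all conjugated by words of length $O(\ell)$. If $\ell\le n/C$ with $C$ large, then (\ref{Xcost}) applies. This proves (1).

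\medskip
\noindent\emph{Step 4. The invariant.} Define a bilinear form $\Lambda\times\Lambda\to\Z J$ by
\[
\langle ux_q,\ u'jy_q\rangle=j\,\val(q,u'^{-1}u),\qquad\langle x_*,\ jy_*\rangle=j
\]
for $q\in Q$, $u,u'\in U_q$ and $j\in J$. Let it vanish on all other ordered pairs of basis elements. It is $P$-equivariant, with $P$ acting on $\Z J$ through $J$.

For each $\phi$ on our list, the form vanishes on the subgroup $\Lambda_\phi$ generated by $\psi(P)\lambda_\alpha$ and $\psi(P)\lambda_\beta$. In (i) this is immediate. In (ii), equivariance reduces it to $\langle\psi(u)\lambda_\alpha,\lambda_\beta\rangle=0$, which is (\ref{val}).

Define a 1-cochain on the Cayley graph of $G$ as follows. The edge labelled by a lamp letter $\xi$ and leaving the vertex $\lambda\gamma$, where $\lambda\in\Lambda$ and $\gamma\in P$, has value $\langle\lambda,\gamma\xi\rangle$. All other edges have value $0$. The integral around a relator of $P$, or around the commutator of a lamp letter with a generator fixing it, is $0$. The integral around the marker relator based at $\lambda\gamma$ is the $J$-coordinate of $\gamma$.

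If a word $z$ represents $1$ in $L$, then the integral around $\phi(z)$ is $0$, from any starting vertex $\lambda_0\gamma_0$. To see this, note that reading $\phi(\alpha)^{\pm1}$ or $\phi(\beta)^{\pm1}$ adds some $\lambda'\in\gamma_0\Lambda_\phi$ to the current $\Lambda$-coordinate $\lambda\in\lambda_0+\gamma_0\Lambda_\phi$. The form vanishes between two translates of $x$-letters, and between two translates of $y$-letters. So the contribution is $\langle\lambda,\lambda'\rangle=\langle\lambda_0,\lambda'\rangle$. The elements $\lambda'$ sum to zero.

Now extend the cochain to the Cayley graph of $\Gamma$. On the subgraph spanned by $G\times K$, which we call the \emph{base}, pull it back from $G$. For each $\phi$, choose a representative $b$ of each left coset of $\{\phi(l)l:l\in L\}$ in $G\times K$. To the $s_\phi$-edge ending at $b\phi(l)l$, assign the integral along the path from $b$ that reads $\phi(z)$, where $z$ is any word for $l$. This is well defined by the previous paragraph. Give all remaining edges the value $0$.

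By construction the integral around every HNN relator is $0$. So the only 2-cells with non-zero integral are the marker cells in the base, and each of these has integral $\pm j$, where $j$ is its $J$-coordinate. Let $\I(w)$ be the integral around the loop that reads $w$ from $1$. The claims in (2) about null-sequences and area follow.

Consider a path from $1$ to a vertex of the base. By Britton's lemma, each of its excursions out of the base reads a word $s_\phi^{\pm1}zs_\phi^{\mp1}$ representing some $l$ or $\phi(l)l$. As in Step 3, the length of $l$ in $L$ is at most a constant times that of the excursion. Replace the excursion by a short spelling of $l$ or $\phi(l)l$. This leaves the integral unchanged: it is $0$ in the first case, and in the second it is the difference of the values on the two $s_\phi$-edges. After projecting to $G$, we obtain a path that is at most a constant times as long as the original and has the same integral.

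If $j$ is in the support of $\I(w)$, then every diagram for $w$ has a vertex mapping to the base with $J$-coordinate $j$. Applying the previous paragraph to a shortest path to that vertex completes the proof of (2). Applying it to $w$ itself and projecting to $J$ gives (3), because an edge at a vertex with $J$-coordinate $j$ contributes a combination of $j$ and terms $j\,\val(q,u)$. Lastly $\I(X_q(u))=\val(q,u)$, which gives (4). \hfill$\Box$

\section{A machine that follows the layered graphs}\label{machine}

\noindent\emph{Proof of Proposition \ref{precise}.} For each large $n$, let $\G_n$ be the graph of Corollary \ref{graph} for $d=d(n)$, with apex $o_n$. Take the disjoint union of these graphs, and add a vertex $\circ$ with an edge to every $o_n$.

Give each vertex $\nu$ of $\G_n$ a name $\kappa_\nu$. This is a positive word in $a_0,a_1$ that records in binary the number $n$, the tree containing $\nu$, and the place of $\nu$ in that tree. Distinct vertices of the union have distinct names. In both cases (I) and (II), $|\kappa_\nu|=O(\log N)=O(g)$. Put
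\[
\theta_\nu=\kappa_\nu\,e^{g(n)}\,\kappa_\nu,\qquad\theta_\circ=1,\qquad\pos(\nu)=(\theta_\nu,\theta_\nu)\in J.
\]
To an edge $\nu_1\to\nu_2$ assign the path in $J$ from $\pos(\nu_1)$ to $\pos(\nu_2)$ that reads $\theta_{\nu_1}^{-1}\theta_{\nu_2}$ in the first coordinate and then in the second. It has length $O(g)$, and each of its points has a coordinate equal to $\theta_{\nu_1}$ or $\theta_{\nu_2}$.

\medskip
\noindent\emph{Labels.} A \emph{label} $\omega$ consists of $n$, an edge $\nu_1\to\nu_2$ with $\nu_2\in\G_n$, and a number of steps along the path for that edge. Write $\pos(\omega)$ for the point reached. If the path is unfinished, $\omega$ has one successor, obtained by taking the next step, and that step is its move. Otherwise $\omega$ drops a marker, and its successors are the beginnings of the paths for the edges leaving $\nu_2$, with trivial moves.

A label has $O(\log N)$ bits. We store it in a fixed number of registers with values in $[0,N]$, the first of which holds $R(n)$. For the \emph{initial label}, at the beginning of the edge $\circ\to o_n$, let the other registers be zero.

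Consider any tuple with entries bounded by $N(n)$ and first entry at most $R(n)$. By constructibility, a Turing machine can decide whether it is a label, and if so find its successors, moves and marker, in space $O(\log N)$ and time $(\log N)^{O(1)}$.

We simulate this by a program $\Pi$ of assignments and tests in the usual way \cite{FMR}. Cut the tape into a bounded number of blocks, each held in a register as a number at most $b$, and try $b=2,4,8,\dots$ until the tape fits. A step of the Turing machine takes $O(N)$ instructions. So $\Pi$, started with its work registers zero, halts within $O(N^2)$ instructions and uses numbers of size $O(N)$. It does not alter the label registers. It leaves the successors in work registers, and its halting state specifies the fork. A tuple that is not a label has no successors and no marker.

\medskip
\noindent\emph{The machine.} Proposition \ref{simulation} requires bounds from \emph{every} starting configuration. We therefore add a register $B$ and three clock registers, and run the following program.
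\begin{enumerate}
\item Set the work registers and the clock to zero.
\item Run $\Pi$. Before each of its instructions, check that the work registers lie in $[-B,B]$ and the clock registers in $[0,B]$, and advance the clock as a three-digit counter in base $B+1$. If a check fails or the clock overflows, increase $B$ by one and go to line 1.
\item When $\Pi$ halts, fork as it directs. Each branch copies its successor into the label registers and goes to line 1.
\end{enumerate}

Start anywhere with registers bounded by $R(n/2)$. The clock ensures that every branch stops or reaches line 1 within $O(N^3)$ instructions, passing at most one fork. At that point the registers are bounded by $R(n/2)+O(1)\le R(n)$.

From then on every completed run of $\Pi$ is correct, and all labels that occur belong to graphs $\G_{n'}$ with $n'\le n$. No run is abandoned once $B$ exceeds a suitable multiple of $N$. So the registers remain $O(N)$, and there are $O(N^4)$ instructions between consecutive forks. After a first move of length at most one, the positions have the form $\pos(\omega)^{-1}\pos(\omega')$, and so have length $O(g)$. By Corollary \ref{graph}, the hypotheses of Proposition \ref{simulation} hold with
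\[S=O(2^{50d}g),\qquad S'=O(N^4S).\]
Since $n\le N$, part (1) of that proposition gives (a).

Let $\val(\omega)$ be the value of a configuration at line 1 with label $\omega$. If $\omega$ lies on the edge $\nu_1\to\nu_2$, then
\begin{equation}\label{label}
\pos(\omega)\,\val(\omega)=\sum_{\nu'}\pi_{\nu_2}(\nu')\,\pos(\nu').
\end{equation}
The value of an arbitrary configuration is a sum of terms, each of which is $1$ or $j\,\val(\omega)$ with $|j|\le1$.

\medskip
\noindent\emph{The lower bounds.} Fix $n$. For a null-homotopic word $w$ and a vertex $\nu\in\G_n$, let $c_w(\nu)$ be the coefficient of $\pos(\nu)$ in $\I(w)$. Applying part (4) to the initial label gives a word $w_n$ of length $O(n)$ with $c_{w_n}=\pi_{o_n}$. Part (2) gives $\Area(w_n)\ge2^d$ and $\Diam(w_n)\ge g/C$.

For filling length, we claim that for every null-homotopic word $w$,
\begin{equation}\label{defects}
c_w\ \text{ has at most }\ 1+3C|w|/(g-1)\ \text{ defects.}
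\end{equation}
Take the path in $J$ given by part (3). Call $\nu\in\G_n$ \emph{visited} if some point within distance one of the path has a coordinate whose reduced form begins with $\kappa_\nu e^{g}$. That coordinate of the path must then cross the $g-1$ edges from $\kappa_\nu$ to $\kappa_\nu e^{g-1}$. These segments of the Cayley tree of $F$ are disjoint for distinct $\nu$. So at most $C|w|/(g-1)$ vertices are visited.

By part (3) and (\ref{label}), $\I(w)$ is an integer combination of two kinds of term. The first kind are elements $j$ on the path, and these contribute to $c_w$ only at visited vertices. The second kind are the sums
\[\tau\sum_{\nu'}\pi_{\nu_2}(\nu')\,\pos(\nu'),\]
where $\tau\in J$, and $\omega$ is a label on an edge $\nu_1\to\nu_2$ with $\tau\,\pos(\omega)$ within distance one of the path. The edge may belong to any of the graphs. There are two cases.

\medskip
\noindent\emph{Case 1: $\tau=1$.} The term contributes nothing unless $\nu_2\in\G_n$, and then it contributes $\pi_{\nu_2}$, whose only defect is $\nu_2$. A coordinate of $\pos(\omega)$ is $\theta_{\nu_1}$ or $\theta_{\nu_2}$. So $\nu_2$ is the apex, or is visited, or is a child of a visited vertex.

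\medskip
\noindent\emph{Case 2: $\tau\ne1$.} Suppose the term contributes at $\nu\in\G_n$. Then both coordinates of $\tau$ equal $\theta_\nu\theta_{\nu'}^{-1}$ for some $\nu'\notin\{\nu,\circ\}$. So a coordinate of $\tau\,\pos(\omega)$ equals $\theta_\nu\theta_{\nu'}^{-1}\theta_{\nu''}$ with $\nu''\in\{\nu_1,\nu_2\}$. If $\nu''=\nu'$, this is $\theta_\nu$. Otherwise no letter $e$ cancels in the product, because distinct names are distinct elements of $\langle a_0,a_1\rangle$. Either way the reduced form begins with $\kappa_\nu e^{g}$, so $\nu$ is visited.

\medskip
A function supported on visited vertices has defects only at those vertices and their children. So every defect of $c_w$ is the apex, a visited vertex, or a child of one. This proves (\ref{defects}).

Now take any null-sequence for $w_n$. By part (2), the associated functions $c_w$ pass from $\pi_{o_n}$ to $0$, changing at no more than one vertex in each step. By Corollary \ref{graph}, one of them has at least $d/2$ defects. By (\ref{defects}), the corresponding word has length at least $(d/2-1)(g-1)/(3C)$. Since $d\to\infty$, this proves (b), after enlarging $C$. \hfill$\Box$

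\section{Examples}

We first return to the questions of Section \ref{known}.

\begin{cor}\label{extreme}
There is a finitely presented group with
\[g_0(n)\simeq n,\qquad h_0(n)\simeq2^n,\qquad f_0(n)\simeq2^{2^n}.\]
\end{cor}

\noindent\emph{Proof.} Apply case (II) of Theorem \ref{optimal} with $g(n)=n$ and $f(n)=2^{2^n}$. We have $n2^n\simeq2^n$, and $f^\varepsilon\simeq f$ for every $\varepsilon>0$. \hfill$\Box$

\medskip
This one group answers the questions of Gromov, of Stallings, and of Gersten and Riley in the negative. It also shows that the double exponential bound of Cohen and Gersten, and the exponential bound on $h_0$ in terms of $g_0$, are sharp. In the remaining examples AD-pairs are stated up to constants.

\medskip
\noindent\textbf{Example} \emph{Polynomial Dehn function.} There is a group with AD-pair $(n^{13},n)$ and $h_0\simeq n\log n$. So the logarithm is needed even when the diameter is linear and the area is polynomial.

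\medskip
\noindent\textbf{Example} \emph{Linear diameter and polynomial filling length.} For each rational $a>0$ there is a group with AD-pair $(2^{\lceil n^a\rceil},n)$ and $h_0\simeq n^{1+a}$. The case $a=1$ shows that $h_0\preceq g_0^2$ cannot be improved for groups that do have the AD-pair $(\exp g_0,g_0)$.

\medskip
\noindent\textbf{Example} \emph{The exponent $2$.} For each integer $k\ge1$ there is a group with AD-pair $(n^{2k+11},n^k)$ and $h_0\simeq n^k\log n$. Taking $k$ large shows that Theorem \ref{upper} becomes false if $f/g^2$ is replaced by $f/g^{2+\delta}$, for any $\delta>0$.

\medskip
\noindent\textbf{Open question} When $f\le g^2$, Theorem \ref{upper} gives $h_0\preceq g$, which cannot be improved when $g\simeq g_0$. Theorem \ref{optimal} leaves a gap just above this range: for $g=n^k$ it does not treat $f$ between $g^2$ and $g^{2+11/k}$. Is Theorem \ref{upper} attained there too? For instance, given $\delta>0$, is there a finitely presented group with AD-pair $(n^{2+\delta},n)$ whose filling length function is not linear?

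\begin{thebibliography}{99}

\bibitem{AC} S.~Aanderaa and D.~E. Cohen. Modular machines, the word problem for finitely presented groups and Collins' theorem. In \emph{Word Problems II}, pages 1--16. North-Holland, 1980.

\bibitem{BHM} L.~Bartholdi, I.~Hartarsky and I.~Mitrofanov. Super-Arrhenius relaxation of the triangular plaquette model in any dimension. arXiv:2606.16259.

\bibitem{BMS} G.~Baumslag, C.~F. Miller III and H.~Short. Isoperimetric inequalities and the homology of groups. \emph{Invent. Math.}, 113:531--560, 1993.

\bibitem{Birget} J.-C. Birget. Functions on groups and computational complexity. arXiv:math/0202124.

\bibitem{Bridson} M.~R. Bridson. Combings of semidirect products and 3-manifold groups. \emph{Geom. Funct. Anal.}, 3:263--278, 1993.

\bibitem{Cohen} D.~E. Cohen. Isodiametric and isoperimetric inequalities for group presentations. \emph{Int. J. Algebra Comput.}, 1(3):315--320, 1991.

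\bibitem{FMR} P.~C. Fischer, A.~R. Meyer and A.~L. Rosenberg. Counter machines and counter languages. \emph{Math. Systems Theory}, 2:265--283, 1968.

\bibitem{FK} S.~Frankel and M.~Katz. The Morse landscape of a Riemannian disc. \emph{Ann. Inst. Fourier}, 43(2):503--507, 1993.

\bibitem{Gersten91} S.~Gersten. The double exponential theorem for isodiametric and isoperimetric functions. \emph{Int. J. Algebra Comput.}, 1(3):321--327, 1991.

\bibitem{Gersten93} S.~Gersten. Isoperimetric and isodiametric functions of finite presentations. In \emph{Geometric Group Theory I}, LMS Lecture Notes 181. Cambridge Univ. Press, 1993.

\bibitem{Gersten95} S.~Gersten. Asynchronously automatic groups. In Charney, Davis and Shapiro, editors, \emph{Geometric Group Theory}, pages 121--133. de Gruyter, 1995.

\bibitem{GR} S.~Gersten and T.~Riley. Filling length in finitely presentable groups. \emph{Geom. Dedicata}, 92:41--58, 2002. arXiv:math/0008030.

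\bibitem{Gromov} M.~Gromov. Asymptotic invariants of infinite groups. In \emph{Geometric Group Theory II}, LMS Lecture Notes 182. Cambridge Univ. Press, 1993.

\bibitem{Higman} G.~Higman. Subgroups of finitely presented groups. \emph{Proc. Roy. Soc. Ser. A}, 262:455--475, 1961.

\bibitem{LNR} Y.~Liokumovich, A.~Nabutovsky and R.~Rotman. Contracting the boundary of a Riemannian 2-disc. \emph{Geom. Funct. Anal.}, 25:1543--1574, 2015. arXiv:1205.5474.

\bibitem{NW} N.~Nisan and A.~Wigderson. Hardness vs randomness. \emph{J. Comput. System Sci.}, 49:149--167, 1994.

\bibitem{Riley} T.~Riley. Filling functions. In \emph{The Geometry of the Word Problem for Finitely Generated Groups}. Birkh\"auser, 2007. arXiv:math/0603059.

\bibitem{SBR} M.~Sapir, J.-C. Birget and E.~Rips. Isoperimetric and isodiametric functions of groups. \emph{Ann. of Math.}, 156:345--466, 2002.

\end{thebibliography}

\end{document}
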